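# Beyond Westwick's bound for spaces of matrices of constant rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $l(r,m,n)$, for $m\le n$, be the largest dimension of a linear space of complex $n\times m$ matrices of constant rank $r$. Westwick proved in 1987 that $n-r+1\le l(r,m,n)\le m+n-2r+1$. We determine when the upper bound is attained, for all but four pairs of coranks $(m-r,n-r)$. When $n-r+4\ge\pi^2(m-r-1)^2$, we replace it by the optimal bound $n-r+2$. We also show that there is no five-dimensional space of square matrices of constant corank two. For skew-symmetric matrices, this proves the non-existence conjecture stated by Boralevi and Mezzetti.

## 1. Introduction

We work over $\mathbb C$. A linear space of matrices has *constant rank* $r$ if all its nonzero elements have rank $r$. Throughout, $2\le r\le m\le n$ and
$$a=m-r\ \le\ b=n-r .$$

### Previous results

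Following Sylvester [Sy], Westwick [W1] proved
$$b+1\le l(r,m,n)\le a+b+1. \tag{1}$$
He also showed that $l=b+1$ unless $b+1$ divides $(m-1)!/(r-1)!$. The upper bound is attained if $a=0$, and if $a=1$ and $b+1$ divides $r$ [W2].

Better bounds are known when $r$ is small compared with the size [Be, EM], and for symmetric matrices [IL]. For large $r$, (1) has remained the best general bound. Ellia and Menegatti [EM] point out that its sharpness is unknown already for $a=b=2$. In that case Westwick [W3] found congruence obstructions, which leave infinitely many sizes open, starting with $34\times34$.

The skew-symmetric case of corank two has received particular attention. Four-dimensional spaces exist in sizes 10 and 14 [W3, BFM]. Boralevi and Mezzetti [BM] study three-dimensional spaces and state the conjecture that five-dimensional ones do not exist. The question is also posed in [Me].

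### New results

**Theorem A.** *Suppose $(a,b)\notin\{(2,3),(2,4),(2,5),(3,3)\}$. Then $l(r,m,n)=m+n-2r+1$ if and only if either $a=0$, or $a=1$ and $b+1$ divides $r$.*

For fixed $a$ and large $b$, we determine $l$ to within one, for every $r$.

**Theorem B.** *If $a\ge1$ and $b+4\ge\pi^2(a-1)^2$, then*
$$l(r,m,n)\le n-r+2 .$$
*Equality holds whenever $b+1$ divides $r$.*

**Theorem C.** *There is no five-dimensional space of $(r+2)\times(r+2)$ matrices of constant rank $r$. In particular, there is no skew-symmetric one.*

Theorem B rests on a general fact about vector bundles. For a bundle $F$ of rank $a\le d$ on $\mathbb P^d$, regard the Chern classes as integers. The *Chern roots* $\alpha_i\in\mathbb C$ are defined by $\sum c_j(F)x^j=\prod_{i=1}^a(1+\alpha_ix)$.

**Theorem D.** *Every nonzero Chern root $\alpha$ of a nef bundle of rank $a\le d$ on $\mathbb P^d$ satisfies*
$$|\arg\alpha|\le\frac{(a-1)\pi}{d+1}.$$

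Equality is attained by $T_{\mathbb P^d}(-1)$.

We do not settle the four pairs excluded in Theorem A. Equality in one of them would give a non-split bundle of rank 2 on $\mathbb P^5$, $\mathbb P^6$ or $\mathbb P^7$, or of rank 3 on $\mathbb P^6$, because the Chern classes (4) below violate Newton's inequalities. No such bundle is known over $\mathbb C$. We also do not determine the sizes in which four-dimensional skew-symmetric spaces of corank two exist.

### Methods

Theorem C is proved by taking the third symmetric power of the matrix, viewed as a two-term complex.

For the other theorems we run the hard Lefschetz argument of Bloch and Gieseker [BG] in every degree and on every linear subspace. This gives positivity for Schur polynomials in the Chern roots whose degree can far exceed $d$. The link between Hodge theory in two variables and totally positive Toeplitz matrices appears in [MMS]. The passage from total positivity to a sector follows Schoenberg [Sc]. In rank two, Theorem D is a familiar consequence of the positivity of Segre classes. Theorem A needs finer inequalities, which we obtain from a discrete maximum principle.

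## 2. The associated bundles

A space of dimension $d+1$ and constant rank $r$ gives an exact sequence of vector bundles on $\mathbb P^d$, together with its transpose:
$$\begin{aligned}
&0\to F^*(-1)\to\mathcal O(-1)^m\to\mathcal O^n\to E\to0,\\
&0\to E^*(-1)\to\mathcal O(-1)^n\to\mathcal O^m\to F\to0 .
\end{aligned}\tag{2}$$
The bundles $F$ and $E$ are globally generated, of ranks $a$ and $b$.

Assume $d>b$ and put $e_j=c_j(F)$. Let $H$ be the hyperplane class. Since $c(E(1))=(1+H)^nc(F^*)$ and $E$ has rank $b$,
$$\sum_{j=0}^a(-1)^je_j\binom n{\ell-j}=0\qquad(b<\ell\le d).\tag{3}$$

**Lemma 2.1.** *If $d=a+b$, then*
$$e_j=\binom aj\frac{r(r+1)\cdots(r+j-1)}{d(d-1)\cdots(d-j+1)}.\tag{4}$$

*Proof.* Write $\binom n{\ell-j}=n!\,u_j\,p_\ell(j)$, where
$$u_j=\frac1{(d-j)!\,(r+j-1)!},\qquad p_\ell(y)=\prod_{s=\ell+1}^d(s-y)\prod_{s=n-\ell+1}^{r-1}(s+y).$$
The $a$ polynomials $p_\ell$ have degree $a-1$. They are independent, since $p_\ell(\ell)\ne0$ and $p_\ell(\ell')=0$ for $\ell<\ell'\le d$. So (3) says that $\sum(-1)^je_ju_jp(j)=0$ for every polynomial $p$ of degree less than $a$. This forces $e_ju_j=u_0\binom aj$. ∎

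We also recall Westwick's example, in terms of binary forms. Suppose $b+1$ divides $r$. A nonzero binary form $f$ of degree $b+1$ defines a map
$$S^r\mathbb C^2\to S^{r+b-1}\mathbb C^2,\qquad g\mapsto f_xg_y-f_yg_x .$$
The Jacobian vanishes exactly when $g^{b+1}$ is proportional to $f^r$. So the kernel is spanned by $f^{r/(b+1)}$, and the rank is $r$. Adding $a-1$ zero columns gives
$$l(r,m,n)\ge b+2\qquad\text{if }a\ge1\text{ and }(b+1)\mid r.\tag{5}$$

## 3. Proof of Theorem C

Suppose (2) exists with $a=b=2$ and $d=4$. Apply Lemma 2.1 to the matrix and to its transpose. Both $E$ and $F$ have
$$c_1=c:=r/2>0,\qquad c_2=c(2c+1)/6 .$$
Thus $E^*\cong E(-c)$ and $F^*\cong F(-c)$. Put
$$N=F^*(-1),\qquad G=S^2E\otimes F^*,$$
and note that $G^*\cong G(-c)$.

**Step 1: the cohomology of $F$.** Splitting the second sequence of (2) into short exact sequences gives
$$H^1(F(t))\cong H^3(E^*(t-1))\ \text{ for all }t,\qquad H^0(F(-2))\cong H^2(E^*(-3)).\tag{6}$$

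Le Potier's theorem [La, 7.3.5] says that $H^i(X,K_X\otimes V)=0$ for $V$ ample and $i\ge\operatorname{rk}V$. Applied to $E(3)$ and $F(3)$, it gives $H^i(E(-2))=H^i(F(-2))=0$ for $i\ge2$. By (6) and Serre duality, $H^0(F(-2))\cong H^2(E(-2))^*=0$. Hence
$$\chi(F(-2))=-h^1(F(-2)).\tag{7}$$

Let $I\subset\mathcal O^n$ be the image of the matrix. Since $H^0(I(-2))=0$, the first sequence of (2) gives
$$H^1(F(-c-3))=H^1(N(-2))=0.\tag{8}$$

**Step 2: the key inequality.** We claim that
$$h^1(G(t))\le h^1(F(t))\qquad\text{for }t\le-2.\tag{9}$$

Let $C=[\mathcal O(-1)^n\to\mathcal O^n]$, in degrees $-1$ and $0$. Its symmetric cube $S^3C$ has the term $\Lambda^i(\mathcal O(-1)^n)\otimes S^{3-i}\mathcal O^n$ in degree $-i$, for $0\le i\le3$. For $t\le-2$, every term of $(S^3C)(t+1)$ is a sum of negative line bundles, and so has only $H^4$. Therefore the hypercohomology group $\mathbb H^0((S^3C)(t+1))$ vanishes.

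The complex $C$ is locally split, with cohomology sheaves $N$ and $E$. Apply the Künneth formula to $C^{\otimes3}$ and take invariants of the symmetric group. This gives $\mathcal H^{-i}(S^3C)=\Lambda^iN\otimes S^{3-i}E$, that is,
$$\mathcal H^{-1}=G(-1),\qquad\mathcal H^{-2}=E(-c-2)=E^*(-2),\qquad\mathcal H^{-3}=0 .$$

Consider the spectral sequence $E_2^{p,q}=H^p(\mathcal H^q(t+1))\Rightarrow\mathbb H^{p+q}$. The term $E_2^{1,-1}$ receives no differential, and the only one leaving it is
$$d_2:H^1(G(t))\to H^3(E^*(t-1)).$$
Since $\mathbb H^0=0$, this map is injective. Now (6) gives (9).

**Step 3: Riemann–Roch.** By Serre duality, (9) and (8),
$$h^3(G(-2))=h^1(G(-c-3))\le h^1(F(-c-3))=0 .$$
Using (9) again, and then (7), we get
$$\chi(G(-2))\ge-h^1(G(-2))\ge-h^1(F(-2))=\chi(F(-2)).\tag{10}$$

Put $D=c(c+2)/3>0$. The Chern roots of $E$ and $F$ are $c/2\pm\delta$, with $4\delta^2=-D$. Those of $G$ are $c/2\pm3\delta$ and, twice each, $c/2\pm\delta$. By Riemann–Roch, a Chern root $x$ of a bundle $V$ contributes
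$$\binom{x+2}4=\frac{y^4-10y^2+9}{384},\qquad y=2x+1,$$
to $\chi(V(-2))$. So $\chi(G(-2))-\chi(F(-2))$ is the sum of this expression over $y=c+1+2j\delta$, for $j=\pm1,\pm3$. Since $(c+1)^2=3D+1$, we find
$$\sum y^2=4-8D,\qquad\sum y^4=4-96D-160D^2 .$$
Thus
$$\chi(G(-2))-\chi(F(-2))=-\frac{D(10D+1)}{24}<0,$$
which contradicts (10). ∎

## 4. Chern roots of nef bundles

In this section $F$ is any nef bundle of rank $a\le d$ on $\mathbb P^d$, with Chern roots $\alpha_i$. For real $\tau>0$, put $\beta_i=\alpha_i+\tau$.

We write $h_j$ for the complete symmetric polynomials (zero for $j<0$) and $s_\lambda$ for the Schur polynomials. The partition $(j^i)$ has $i$ parts equal to $j$. By the Jacobi–Trudi formula, $s_{(j^i)}=\det(h_{j+p-q})_{0\le p,q<i}$.

**Proposition 4.1.** *If $1\le i\le a$ and $0\le j\le d+1-i$, then $s_{(j^i)}(\beta)>0$. In particular, $\beta_1\cdots\beta_a>0$.*

*Proof.* We may assume $j\ge1$. Restrict $F$ to a linear subspace $\mathbb P^{i+j-1}$. Let $\varpi:Z\to\mathbb P^{i+j-1}$ be the projective bundle of one-dimensional quotients, so that $\dim Z=i+j+a-2$. The class $\xi=c_1(\mathcal O_Z(1))+\tau H$ is Kähler, and
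$$\varpi_*\xi^{a-1+s}=h_s(\beta)H^s .$$

The classes $\xi^pH^{i-1-p}$, for $0\le p<i$, form a basis of $H^{2i-2}(Z,\mathbb R)$. By hard Lefschetz, the form $\int_Zxy\,\xi^{j+a-i}$ on this space is nondegenerate. Its matrix is $(h_{j+p+q-i+1}(\beta))$, whose determinant is $\pm s_{(j^i)}(\beta)$.

So $s_{(j^i)}(\beta)$ is a real polynomial in $\tau$ with no positive root. Its leading coefficient $s_{(j^i)}(1,\dots,1)$ is positive, and the result follows. ∎

*Proof of Theorem D.* We use Fekete's lemma [Pi, Lemma 2.1]. It concerns a real matrix with $i$ columns and at least $i$ rows. If all maximal minors of the first $i-1$ columns are positive, and all $i\times i$ minors on consecutive rows are positive, then all $i\times i$ minors are positive.

Apply it successively to the matrices $(h_{t-q}(\beta))_{0\le t\le d,\ 0\le q<i}$, for $i=1,\dots,a$. By Proposition 4.1, we obtain $s_\lambda(\beta)>0$ whenever $\lambda$ has at most $i$ parts and $\lambda_1\le d+1-i$.

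Now add one row, and consider
$$B=(h_{t-q}(\beta))_{0\le t\le d+1,\ 0\le q<a}.$$
Its maximal minors are the $s_\lambda(\beta)$ with at most $a$ parts and $\lambda_1\le d+2-a$. Each has the form $(\beta_1\cdots\beta_a)^{\lambda_a}s_\mu(\beta)$, where $\mu$ has at most $a-1$ parts and $\mu_1\le d+1-(a-1)$. So they are all positive.

It follows that no vector $y$ in the column space of $B$ has a subsequence of $a+1$ entries with strictly alternating signs. Otherwise, take the corresponding rows of $(B\,|\,y)$. Their determinant vanishes, yet all terms in its expansion along $y$ are nonzero and have the same sign.

The columns of $B$ form a basis of the real solutions $(y_0,\dots,y_{d+1})$ of the linear recurrence with characteristic polynomial $\prod(x-\beta_i)$. Suppose some $\beta_i=\rho e^{\sqrt{-1}\,\theta}$ has $(a-1)\pi/(d+1)<\theta\le\pi$. Then $y_t=\rho^t\sin(t\theta-\eta)$ is a solution.

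For small $\eta>0$, the numbers $t\theta-\eta$ avoid $\pi\mathbb Z$. They start below $0$, end above $(a-1)\pi$, and increase in steps of at most $\pi$. So they visit each interval $((s-1)\pi,s\pi)$, for $0\le s\le a$. This gives $a+1$ alternating entries, a contradiction.

The $\beta_i$ are closed under conjugation, so they all lie in the sector. Let $\tau\to0$. ∎

## 5. Proof of Theorem B

The following lemma is essentially due to Obreschkoff [Ob].

**Lemma 5.1.** *Let $f$ be a real polynomial of degree $d$ with $d$ distinct real roots. Then each of the following also has $d$ distinct real roots:*

1. *$f-\alpha f'$, for $\alpha\in\mathbb R$;*
2. *$g=f-2\rho\cos\theta\,f'+\rho^2f''$, for $\rho>0$ and $|\theta|<1/\sqrt d$.*

*Proof.* For the first part with $\alpha\neq0$, apply Rolle's theorem to $e^{-x/\alpha}f$. This function vanishes at $d$ points and tends to zero at one end of the line.

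For the second part, rescale $x$ so that $\rho=1$. Let $z_1<\dots<z_d$ be the roots of $f$, and put $\phi=f'/f=\sum1/(x-z_i)$. By Cauchy–Schwarz, $\phi'\le-\phi^2/d$. Hence
$$g/f\le1-2\phi\cos\theta+(1-1/d)\phi^2 .$$
There are points $y_i$ with $z_1<y_1<z_2<\dots<z_d<y_d$ and $\phi(y_i)=1/\cos\theta$. At these points
$$g/f\le-1+\frac{1-1/d}{\cos^2\theta}<0,$$
while $g/f\to1$ at $+\infty$. So $g$ alternates in sign along $y_1,\dots,y_d,+\infty$. ∎

Suppose $l(r,m,n)\ge b+3$. Passing to a subspace, we obtain (2) with $d=b+2$. By Theorem D and the hypothesis, every nonzero Chern root of $F$ satisfies
$$|\arg\alpha_i|\le\frac{\sqrt{d+2}}{d+1}<\frac1{\sqrt d}.$$

The Laguerre polynomial
$$f(x)=\sum_{s=0}^d\binom n{d-s}\frac{x^s}{s!}=L_d^{(r-2)}(-x)$$
has $d$ distinct real roots. With $\partial=d/dx$, put
$$g=\prod_i(1-\alpha_i\partial)f=\sum_j(-1)^je_jf^{(j)} .$$
Apply Lemma 5.1 to each real factor and to each pair of conjugate factors. It shows that $g$ has $d$ distinct real roots.

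But equation (3), for $\ell=d$ and $\ell=d-1$, says exactly that $g(0)=g'(0)=0$. This contradiction proves the bound. The statement about equality follows from (5). ∎

## 6. Sharper forms of Newton's inequalities

**Proposition 6.1.** *Let $F$ be nef of rank $a\ge3$ on $\mathbb P^d$, with $k:=d+1-a>a$. Suppose $e_j=c_j(F)>0$ for $0\le j\le a$, and put*
$$x_1=\frac{e_ae_{a-2}}{e_{a-1}^2},\qquad x_2=\frac{e_{a-1}e_{a-3}}{e_{a-2}^2}.$$
*Then there is an angle $\psi$ with $\frac\pi{k+a}\le\psi<\frac\pi{k+1}$ such that*
$$2x_1=1+\tan\psi\cot k\psi,\tag{11}$$
$$(3-4\sin^2\psi)(1-x_2)\le\frac1{x_1}-1.\tag{12}$$
*Moreover,*
$$h_{k+1}(1/\alpha_1,\dots,1/\alpha_a)\ge0.\tag{13}$$

*Proof.* Fix $\tau>0$ as in Section 4. For $0\le i\le a$ and $0\le j\le k+1$, put
$$T_{ij}=s_{(j^i)}(1/\beta_1,\dots,1/\beta_a)=\frac{s_{(j^{a-i})}(\beta)}{(\beta_1\cdots\beta_a)^j}.$$
We have $T_{0j}=1$, and the other $T_{ij}$ are positive by Proposition 4.1. Letting $\tau\to0$ in $T_{1,k+1}>0$ gives (13).

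**A difference equation.** For $j\geq1$, set $T_{-1,j}=T_{a+1,j}=0$. The Desnanot–Jacobi identity gives
$$T_{ij}^2=T_{i-1,j}T_{i+1,j}+T_{i,j-1}T_{i,j+1}\qquad(0\le i\le a,\ 1\le j\le k).$$
In this range, define
$$X_{ij}=\frac{T_{i-1,j}T_{i+1,j}}{T_{ij}^2},\qquad\text{so that}\qquad1-X_{ij}=\frac{T_{i,j-1}T_{i,j+1}}{T_{ij}^2}.$$
Then $X_{0j}=X_{aj}=0$, and $0<X_{ij}<1$ for $0<i<a$. For $0<i<a$ we also set $X_{i0}=1$, which agrees with the first formula. Direct substitution gives, for $0<i<a$ and $0<j<k$,
$$\frac{X_{ij}^2}{X_{i,j-1}X_{i,j+1}}=\frac{(1-X_{ij})^2}{(1-X_{i-1,j})(1-X_{i+1,j})}.\tag{14}$$
This is the classical constant $Y$-system of type A (see [KNS]). As $\tau\to0$, we have $X_{11}\to x_1$ and $X_{21}\to x_2$.

**Comparison solutions.** Take any $\psi\in[\frac\pi{k+a},\frac\pi{k+1})$ and write $[s]=\sin s\psi$. Let $p$ be the least integer with $(k+p)\psi\ge\pi$. Then $2\le p\le a$. Also $[s]>0$ for $1\le s\le k+p-1$, while $[k+p]\le0$. Put
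$$Y_{ij}=\frac{[i][k+i]}{[i+j][k+i-j]},\qquad\text{so that}\qquad1-Y_{ij}=\frac{[j][k-j]}{[i+j][k+i-j]}.$$
On the lattice rectangle $R=\{0<i<p,\ 0<j<k\}$ we have $0<Y<1$, and $Y$ satisfies (14) by substitution. At the lattice points adjacent to $R$ we have:

- on the left ($i=0$) and at the bottom ($j=0$), $X=Y$;
- at the top ($j=k$), $X<1=Y$;
- on the right ($i=p$), $X\ge0\ge Y$, and $X=Y=0$ if $\psi=\pi/(k+a)$.

**A maximum principle.** Put $u=\log(X/Y)$ on $R$ and its top and bottom sides. Put $v=\log\frac{1-Y}{1-X}$ on $R$ and its left and right sides. Both have the sign of $X-Y$. By (14), on $R$,
$$(2u_{ij}-u_{i,j-1}-u_{i,j+1})+(2v_{ij}-v_{i-1,j}-v_{i+1,j})=0.\tag{15}$$

Let $\Omega$ be a connected component of $R\cap\{X>Y\}$, for horizontal and vertical adjacency. Sum (15) over $\Omega$. Each maximal vertical run $j_0\le j\le j_1$ contributes
$$(u_{i,j_0}-u_{i,j_0-1})+(u_{i,j_1}-u_{i,j_1+1}),$$
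and each maximal horizontal run contributes the analogous expression in $v$.

If $X\le Y$ at every neighbour of $\Omega$ outside $\Omega$, all these contributions are positive, which is impossible. So $\Omega$ is adjacent to a point of the right side at which $X>Y$. In the same way, every component of $R\cap\{X<Y\}$ is adjacent to the top side.

**Conclusion.** For $\psi=\pi/(k+a)$, it follows that $X\le Y$ on $R$. In particular $X_{11}\le Y_{11}$. Since $\pi/2<k\psi<\pi$, the function
$$Y_{11}(\psi)=\tfrac12(1+\tan\psi\cot k\psi)$$
decreases strictly on $[\frac\pi{k+a},\frac\pi{k+1})$, with limit $0$. So there is a unique $\psi_0$ in this interval with $Y_{11}(\psi_0)=X_{11}$.

Take $\psi$ slightly larger than $\psi_0$, so that $X_{11}>Y_{11}$. We claim that $X_{21}\ge Y_{21}$. If $p=2$, this holds because $(2,1)$ lies on the right side. Suppose $p\ge3$ and $X_{21}<Y_{21}$. The maximum principle then gives two lattice paths:

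- one from $(1,0)$ through $R\cap\{X>Y\}$ to the right side;
- one from $(2,0)$ through $R\cap\{X<Y\}$ to the top side.

They are disjoint, yet their endpoints alternate along the boundary of $[0,p]\times[0,k]$. This is impossible, and the claim follows.

Let $\psi\to\psi_0$. Then $X_{21}\ge Y_{21}(\psi_0)$, so at $\psi_0$ we have
$$\frac{[3]}{[1]}(1-X_{21})\le\frac{[3]}{[1]}(1-Y_{21})=\frac{[k-1]}{[k+1]}=\frac1{X_{11}}-1 .$$
Here $[3]/[1]=3-4\sin^2\psi_0$. Finally let $\tau\to0$. Since $x_1>0$, the angle $\psi_0$ converges within the stated interval, and we obtain (11) and (12). ∎

## 7. Proof of Theorem A

The case $a=0$ is (1). If $a=1$, equality forces $e_1=r/(b+1)$ to be an integer by (4), and the converse is (5). If $a=2$, Theorem C covers $b=2$ and Theorem B covers $b\ge6$.

It remains to exclude $d=a+b$ when $a\ge3$ and $b\ge4$. Proposition 6.1 applies to $F$, with $k=b+1$. Put
$$L=(a-1)(k+1),\qquad M=2ak-L=(a+1)b+2,\qquad\varepsilon=\frac1{m-2}.$$
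From (4) we get
$$x_1=\frac{(1+\varepsilon)L}{2ak},\qquad\frac1{x_1}-1=\frac{M-\varepsilon L}{(1+\varepsilon)L},\qquad1-x_2=\frac{M+4-3\varepsilon L}{3(1-\varepsilon)L}.\tag{16}$$

### The case $b\ge6$

Since $\cot k\psi<0$, equation (11) gives $x_1<1/2$, that is, $2\varepsilon L<M-L$. Cross-multiplying shows that this implies the first inequality in
$$\frac{M-\varepsilon L}{1+\varepsilon}\le\frac{M-3\varepsilon L}{1-\varepsilon}\le\frac M{M+4}\cdot\frac{M+4-3\varepsilon L}{1-\varepsilon}.$$
The second inequality is immediate. Therefore
$$0<\frac1{x_1}-1\le\frac{3M}{M+4}(1-x_2),$$
and (12) yields $\sin^2\psi\ge3/(M+4)$. Since $1/\sin^2\psi\ge1/\psi^2+1/3$, it follows that $\psi^2\ge3/(M+3)$.

So $z=k\psi\in(\pi/2,\pi)$ satisfies
$$z^2\ge\frac{3(b+1)^2}{(a+1)b+5}\ge w(a,b):=\frac3{a+1}\Big(b+2-\frac5{a+1}\Big).\tag{17}$$
The last step uses $(b+1)^2\ge(b+\gamma)(b+2-\gamma)$ with $\gamma=5/(a+1)$.

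Define $\Gamma(w)=-\sqrt w\cot\sqrt w$ on $[\pi^2/4,\pi^2)$. By (11), (16) and $\psi\le\tan\psi$,
$$\Gamma(z^2)\le k(1-2x_1)\le\frac{b-a+2}a.\tag{18}$$

Put $b_0=\max(a,6)$. Direct evaluation gives the following values.

| $a$ | $w(a,b_0)\ge$ | $\Gamma(w(a,b_0))>$ | $(b_0-a+2)/a$ |
|---|---|---|---|
| $3$ | $5$ | $1.75$ | $5/3$ |
| $4$ | $4.2$ | $1.06$ | $1$ |
| $5$ | $3.58$ | $0.62$ | $3/5$ |
| $6,7$ | $3.12$ | $0.34$ | $\le1/3$ |
| $\ge8$ | $3$ | $0.28$ | $\le1/4$ |

On its domain,
$$\Gamma'(w)=\frac1{2\sin^2\sqrt w}-\frac{\cot\sqrt w}{2\sqrt w}\ge\frac12 .$$
So (17) and the table give
$$\Gamma(z^2)\ge\Gamma(w(a,b_0))+\frac{3(b-b_0)}{2(a+1)}>\frac{b_0-a+2}a+\frac{b-b_0}a .$$
This contradicts (18).

### The five remaining pairs

These are $(3,4)$, $(3,5)$, $(4,4)$, $(4,5)$ and $(5,5)$. Put $t=1/(m-1)$, so that $1+\varepsilon=1/(1-t)$. Since $\psi\ge\pi/(k+a)$, equations (11) and (16) give
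$$\frac L{ak(1-t)}\le1+\tan\frac\pi{k+a}\cot\frac{k\pi}{k+a}.$$
As $1/t$ is an integer, this yields $t\le t_0$, with $t_0$ as in the table below.

By (4), the numbers $(m-1)/\alpha_1,\dots,(m-1)/\alpha_a$ have elementary symmetric functions
$$\sigma_i=\binom ai\prod_{s=0}^{i-1}\frac{k+s}{1-st}.$$
Their complete symmetric functions satisfy $h_j=\sum_{i\ge1}(-1)^{i-1}\sigma_ih_{j-i}$. This recurrence gives
$$h_{k+1}=\frac{\kappa\,P(t)}{(1-t)^3(1-2t)^2\prod_{s=3}^{a-1}(1-st)},$$
with the following data.

| $(a,b)$ | $t_0$ | $\kappa$ | coefficients of $1,t,t^2,\dots$ in $P$ |
|---|---|---|---|
| $(3,4)$ | $1/30$ | $225$ | $-29,\ -4831,\ 69345,\ -270225,\ 405000,\ -202500$ |
| $(3,5)$ | $1/66$ | $15552$ | $-37,\ -1127,\ 28620,\ -142722,\ 262440,\ -157464$ |
| $(4,4)$ | $1/27$ | $1600$ | $-26,\ -703,\ 26119,\ -222100,\ 724000,\ -1000000,\ 480000$ |
| $(4,5)$ | $1/47$ | $497664$ | $-3,\ 2,\ 2064,\ -26060,\ 109536,\ -188928,\ 110592$ |
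| $(5,5)$ | $1/40$ | $259200$ | $-10,\ 224,\ 4891,\ -149690,\ 1270125,\ -4545000,\ 7222500,\ -4050000$ |

In each row, the sum of the first three terms of $P$ is convex and is negative at $0$ and at $t_0$. For $0<t\le t_0$, the remaining terms alternate in sign and decrease in absolute value, starting with a negative one. So $P(t)<0$, which contradicts (13). This completes the proof of Theorem A. ∎
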